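\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,centering]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks,urlcolor=blue,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{oss}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbf{T}^3}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\uin}{u^{\mathrm{in}}}
\newcommand{\Rey}{\mathrm{Re}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}
\title[The sharp dissipation threshold for uniqueness]{The sharp dissipation threshold for uniqueness of weak solutions to hyperdissipative Navier-Stokes systems}
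\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35Q30; secondary 35A02, 76D03, 76D05}
\keywords{Navier-Stokes equations, hyperdissipation, non-uniqueness, critical spaces, isolated singularities}

\begin{abstract}
We determine how much dissipation is needed for uniqueness of distributional solutions of the three dimensional Navier-Stokes equations. For a symbol $\mu(|k|)=|k|^{2\theta}/g(|k|)$, with $\theta>1$ and $g$ slowly varying, square integrable solutions are unique if and only if $\int^\infty\lambda^4\mu(\lambda)^{-1}d\lambda<\infty$. For $(-\Delta)^\theta$ this means $\theta>\frac52$. When the integral diverges, every smooth datum has infinitely many solutions that are smooth for positive times. For $(-\Delta)^\theta$ they belong to the \emph{critical} Serrin space $L^{2\theta/(2\theta-1)}_tL^\infty_x$. At and near the threshold we construct solutions that start from rest and are unbounded only at one point of space-time.
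\end{abstract}
\maketitle

\section{Introduction}

We study the system
\begin{equation}\label{MainEq}
  \begin{cases}
    \partial_tu+\Div(u\otimes u)+Du+\nabla p=0,\\
    \Div u=0,
  \end{cases}
\end{equation}
for vector fields of zero mean on $\T=\R^3/\Z^3$. The dissipation is the Fourier multiplier
\[
  \widehat{Du}(k)=\mu(|k|)\hat u(k),\qquad \mu(\lambda)=\frac{\lambda^{2\theta}}{g(\lambda)} .
\]
Throughout, $\theta>1$ and $g$ is a smooth positive function on $[1,\infty)$ with
\begin{equation}\label{Slow}
  \lim_{\lambda\to\infty}\frac{\lambda^jg^{(j)}(\lambda)}{g(\lambda)}=0\qquad\text{for all }j\geq1 .
\end{equation}
The main examples are constants and $g(\lambda)=\log^\beta(10+\lambda)$ with $\beta\in\R$.

For smooth solutions the relevant exponent is $\theta=\frac54$. Lions \cite{L69} proved global regularity for $(-\Delta)^\theta$ with $\theta\geq\frac54$. Tao \cite{T09} showed that a logarithmic loss is allowed at $\theta=\frac54$, and Barbato, Morandin and Romito \cite{BMR14} reached the condition $\int^\infty(\lambda g(\lambda))^{-1}d\lambda=\infty$.

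Weak solutions behave differently. Buckmaster and Vicol \cite{BV19} proved non-uniqueness in $C_tL^2_x$ for the Laplacian. This was extended to $\theta<\frac54$ in \cite{LT20,BCV22}, and by Romito and Triggiano \cite{RT24} to $\theta=\frac54$ with a logarithmic loss of order $\beta>\frac{29}2$. Non-uniqueness does not stop at the Lions exponent. Li, Qu, Zeng and Zhang \cite{LQZZ24} proved it for $\frac54\le\theta<2$ in supercritical spaces, among them $L^p_tL^\infty_x$ with $p<\frac{2\theta}{2\theta-1}$. All these results use convex integration. As far as we know, none gives square integrable solutions for $\theta\geq2$.

This leaves a basic question: which dissipations make \emph{all} weak solutions unique? The natural class is $L^2_{t,x}$, the largest Lebesgue space in which $u\otimes u$ is a distribution. For constant $g$ the equation is invariant under $u(t,x)\mapsto\lambda^{2\theta-1}u(\lambda^{2\theta}t,\lambda x)$, and $L^2_{t,x}$ is critical when $\theta=\frac52$. We prove that uniqueness fails exactly when
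\begin{equation}\label{Diverge}
  \int_1^\infty\frac{\lambda^4}{\mu(\lambda)}\,d\lambda=\infty .
\end{equation}
At $\theta=\frac52$ this reads $\int^\infty g(\lambda)\lambda^{-1}d\lambda=\infty$, a condition of the same form as that of \cite{BMR14}.

The solutions we construct are new also in the range $1<\theta<2$, which includes the equations of Lions and Tao. They start from any smooth datum, are smooth for $t>0$, and can be taken arbitrarily close to any smooth solution in a scaling invariant norm. Near $\theta=\frac52$ we can reduce the singular set to one point.

The mechanism is weakly nonlinear. A stress $S\,\xi\otimes\xi$ applied at a point generates a viscous flow, which we call a stresslet. Up to a pressure, the total Reynolds stress of this flow is a \emph{positive} multiple of $\xi\otimes\xi$. Hence a stresslet amplifies itself while it spreads. If $\ell(t)$ is its size at time $t$, its strength obeys approximately
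\[
  S'=c\,\ell(t)^{-5}S^2,\qquad c>0 .
\]
This equation has a positive solution with $S(0^+)=0$ precisely when \eqref{Diverge} holds.

Several ingredients come from earlier work. That $\iint u\otimes u$ governs the flow at large scales is classical \cite{DS94,BM02}. Transfer from high to low frequencies underlies the ill-posedness results \cite{BP08,CS12}. Hou, Qin, Song and Zhang \cite{HQSZ26} use the same point stress to pass a perturbation from one scale to the next, in a cascade driven by unstable swirls. From convex integration we take the idea of reducing a stress by iteration. Here, however, the stress sits in the initial datum and every iterate is an exact solution. Our point singularities are an analogue of the Haraux-Weissler solutions of the semilinear heat equation \cite{HW82}.

For the Laplacian, solutions that are smooth for $t>0$ and non-unique were constructed by Coiculescu and Palasek \cite{CP25} from critical data, and by Cheskidov, Dai and Palasek \cite{CDP25} from smooth data. Chen, Liu and Yin \cite{CLY26} treat hyperdissipative equations with small subcritical data. Cheskidov and Hou \cite{CH26} allow arbitrarily large $\theta$, for singular solutions that need not be square integrable.

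Section~\ref{s:main} contains the statements and deduces non-uniqueness from an iteration lemma. Section~\ref{s:mult} collects estimates for the multipliers and proves the uniqueness statements. The iteration lemma is proved in Section~\ref{s:iter}, and the point singularities are constructed in Section~\ref{s:point}.

\subsection{Notations}
Frequencies $k$ range over $2\pi\Z^3\setminus\{0\}$, and $\hat f(k)=\int_{\T}fe^{-ik\cdot x}dx$. For $x\in\T$, $|x|$ is the distance to the origin. We write $P_k$ for the orthogonal projection onto $k^\perp$ and $\PP$ for the Leray projector. We fix $T>0$ and set $t_j=2^{-j}T$. Unless stated otherwise, the constants in $\lesssim$ and $\approx$ depend only on $\mu$ and $T$.

Let $\eta_0=\min\{1,\theta-1\}$. By \eqref{Slow} there is a smooth positive $\tilde g$ on $(0,\infty)$, equal to $g$ for large $\lambda$, with
\[
 |\lambda^j\tilde g^{(j)}(\lambda)|\le\eta_0\,\tilde g(\lambda)\qquad\text{for }\lambda>0,\ 1\le j\le6 .
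\]
Indeed, it suffices to interpolate between $\log g(\lambda_0)$ and $\log g$ on $[\lambda_0,2\lambda_0]$, with $\lambda_0$ large. If $g$ is constant we take $\tilde g=g$. Set $\tilde\mu=\lambda^{2\theta}/\tilde g$, and define the diffusion length $\ell(t)$ and the function $\omega(t)$ by
\[
  t\,\tilde\mu(1/\ell(t))=1,\qquad \omega(t)=t/\ell(t)^2 .
\]
For $g\equiv1$ we have $\ell(t)=t^{1/(2\theta)}$. In general, with $\vartheta=2\theta-\eta_0>2$,
\begin{equation}\label{Potter}
  (s/t)^{1/\vartheta}\le \ell(s)/\ell(t)\le (s/t)^{1/(2\theta+1)}\qquad\text{for }0<s\le t .
\end{equation}
Thus $\ell$ is increasing and subadditive, $\omega$ is increasing with $\omega(0^+)=0$, and
\begin{equation}\label{EllInt}
  \int_0^t\frac{ds}{\ell(s)}\lesssim\frac t{\ell(t)},\qquad
  \int_0^t\frac{ds}{\ell(s)^2}\lesssim\omega(t),\qquad
  \sum_{j\geq J}\omega(t_j)\lesssim\omega(t_J).
\end{equation}
The substitution $t=1/\tilde\mu(\lambda)$ shows that \eqref{Diverge} is equivalent to $\int_0^T\ell^{-5}dt=\infty$.

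For a matrix field $F$ we define the kernel $K_t$ and the operator $\K$ by
\[
  K_t*F=-e^{-tD}\PP\Div F,\qquad \K F(t)=\int_0^tK_{t-s}*F(s)\,ds .
\]
The Fourier coefficients of $K_t*F$ are $-ie^{-t\mu(|k|)}P_k\hat F(k)k$. In particular, $K_t$ annihilates scalar multiples of the identity matrix $I$.

\section{Main result}\label{s:main}

\begin{defn}
Let $\uin$ be a divergence-free distribution of zero mean. A divergence-free field $u\in L^2((0,T)\times\T)$ of zero spatial mean is a \emph{weak solution} of \eqref{MainEq} with datum $\uin$ if
\begin{equation}\label{Weak}
  \int_0^T\!\!\int_{\T}\bigl(u\cdot(\partial_t\psi-D\psi)+u\otimes u:\nabla\psi\bigr)\,dx\,dt+\langle\uin,\psi(0)\rangle=0
\end{equation}
for all divergence-free $\psi\in C_c^\infty([0,T)\times\T)$.
\end{defn}

Testing with single Fourier modes shows that \eqref{Weak} is equivalent to
\[
 u=e^{-tD}\uin+\K(u\otimes u).
\]
We measure the size of a field near $t=0$ by its Reynolds numbers
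\[
  \Rey_j(u)=\esssup_{t_{j+1}\le t\le t_j}\ \frac t{\ell(t)}\|u(t)\|_{L^\infty},\qquad j\geq0 .
\]

\begin{thm}\label{MainThm}
Let $\theta>1$ and let $g$ satisfy \eqref{Slow}.
\begin{enumerate}
\item If \eqref{Diverge} fails, there is at most one weak solution with a given datum, and it is smooth for $t>0$.
\item Assume \eqref{Diverge}. Let $\uin$ be smooth, let $v$ be a smooth solution on $[0,T]$ with any initial value, and let $\delta>0$. Then there is a weak solution $u$ with datum $\uin$, smooth on $(0,T]\times\T$, such that
\begin{equation}\label{MainEst}
  \sum_{j\geq0}\Rey_j(u-v)^r\le C_r\,\delta^r\qquad\text{for every }r>1,
\end{equation}
where $C_r$ depends only on $r$, $\mu$ and $T$. In particular, every smooth datum has infinitely many weak solutions.
\item In either case, at most one weak solution with a given datum satisfies $\sum_j\Rey_j(u)<\infty$.
\end{enumerate}
\end{thm}

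Part (3) shows that the range $r>1$ in \eqref{MainEst} is optimal. When $g$ is constant and $p_*=\frac{2\theta}{2\theta-1}$, we have $(\ell(t)/t)^{p_*}\approx1/t$, and hence $\|u\|_{L^{p_*}_tL^\infty_x}^{p_*}\lesssim\sum_j\Rey_j(u)^{p_*}$. This gives the following consequence.

\begin{cor}\label{MainCor}
Let $\theta>1$ and $\mu(\lambda)=\lambda^{2\theta}\log^{-\beta}(10+\lambda)$. Weak solutions are unique for all data if and only if
\[
 \theta>\tfrac52,\qquad\text{or}\qquad\theta=\tfrac52\ \text{ and }\ \beta<-1 .
\]
If $\beta=0$ and $1<\theta\le\frac52$, every smooth datum has infinitely many weak solutions that are smooth for $t>0$ and satisfy
\[
  u\in L^{\frac{2\theta}{2\theta-1}}(0,T;L^\infty(\T)),\qquad \lim_{t\to0}t^{1-\frac1{2\theta}}\|u(t)\|_{L^\infty}=0 .
\]
\end{cor}

Near the threshold one point suffices to destroy uniqueness.

\begin{thm}\label{PointThm}
There is an absolute constant $\theta_0<\frac52$ with the following property. Assume $\theta>\theta_0$ and \eqref{Diverge}, and let $T$ be small enough. For every sufficiently large $\kappa$ there is a weak solution with zero datum, smooth on $(0,T]\times\T$, such that
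\[
  |u(t,x)|\lesssim\frac{S_0(t)}{(\ell(t)+|x|)^{4}},\qquad
  \|u(t)\|_{L^2}\approx\frac{S_0(t)}{\ell(t)^{5/2}},
\]
where
\[
  S_0(t)=\Bigl(\kappa+\int_t^T\frac{ds}{\ell(s)^5}\Bigr)^{-1}.
\]
Different values of $\kappa$ give different solutions.
\end{thm}

Since $S_0(0^+)=0$, these solutions tend to zero as $t\to0$, uniformly outside any neighbourhood of the origin. For $(-\Delta)^\theta$ with $\theta_0<\theta<\frac52$ we have $S_0(t)\approx t^{\frac5{2\theta}-1}$ near $t=0$. Thus $u$ belongs to every space $L^p_tL^q_x$ with $\frac{2\theta}p+\frac3q>2\theta-1$. For $\theta=\frac52$ we have $S_0(t)\approx1/\log(1/t)$, and $u$ belongs also to every critical space, $\frac5p+\frac3q=4$ with $1\le q\le\infty$.

\begin{oss}[On the hypotheses and the scope]
The assumption $\theta>1$ cannot be dropped from part (2), because for the Laplacian weak solutions in $L^2_tL^\infty_x$ are unique (see \cite{CL22}). It enters through the integrability of $\ell^{-2}$. Our symbols are radial, as in \cite{T09,BMR14}, whereas the logarithm in \cite{RT24} is evaluated at the $1$-norm of $k$.

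We make no claim of bounded kinetic energy near $t=0$. In particular, we do not improve the value $\frac{29}2$ of \cite{RT24} in the class $C_tL^2_x$, and we do not decide whether solutions with finite energy and finite dissipation are unique from smooth data.
\end{oss}

We now set up the iteration. Fix a smooth datum $\uin$. A \emph{stress} is a bounded measurable field $G$ of non-negative symmetric matrices on $\T$, and its mass is $\|G\|=\int_{\T}\Tr G\,dx$. We call $G$ \emph{admissible} if there is a weak solution $u_G$ on $(0,T)$ with datum $\uin-\PP\Div G$ and
\[
  \sup_{0<t\le T}\ell(t)\|u_G(t)\|_{L^\infty}<\infty .
\]
Such a solution is unique by Theorem~\ref{MainThm}(3), since $\Rey_j(u_G)\le C\omega(t_j)$.

\begin{lemma}[Iteration Lemma]\label{IterLemma}
Assume \eqref{Diverge}. There are $\rho_0,C_0>0$, depending only on $\mu$ and $T$, with the following property. Let $G\neq0$ be admissible and $0<\rho\le\rho_0$. For every sufficiently large $J$ and every $\eta>0$ there is an admissible stress $G'\neq0$ such that
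\begin{gather}
  \|G'\|\le\Bigl(1-\frac\rho{30}\Bigr)\|G\|,\label{It1}\\
  \|u_{G'}-u_G\|_{L^\infty([t_J,T]\times\T)}\le\eta,\label{It2}\\
  \int_0^{t_J}\|u_{G'}\|_{L^2}^2\,dt\le C_0\rho\|G\|,\qquad \sum_{j\geq J}\Rey_j(u_{G'})\le C_0\rho .\label{It3}
\end{gather}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{MainThm}(2)]
We may assume $\delta\le\rho_0$. Let $f=\Delta^{-1}(\uin-v(0))$ and $G_0=\nabla f+(\nabla f)^T+cI$, with $c$ so large that $G_0$ is positive definite. Then $\uin-\PP\Div G_0=v(0)$, so $G_0$ is admissible and $u_{G_0}=v$.

Apply Lemma~\ref{IterLemma} repeatedly, with
\[
  \rho_q=\frac\delta{q+1},\qquad\eta_q=2^{-q-1}\delta,\qquad q\geq0,
\]
and with increasing integers $J_q$ so large that $\sum_{j\geq J_q}\Rey_j(v)\le\rho_q$. We obtain stresses $G_q$ and solutions $v_q=u_{G_q}$. Since $\sum\rho_q=\infty$, \eqref{It1} gives
\[
  \|G_q\|\to0,\qquad\sum_q\rho_q\|G_q\|\le30\|G_0\| .
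\]

By \eqref{It2}, $v_q$ converges locally uniformly on $(0,T]\times\T$ to a field $u$, and
\begin{equation}\label{Freeze}
  |v_n-v_{q+1}|\le2^{-q}\delta\qquad\text{for }t\geq t_{J_{q+1}},\ n>q .
\end{equation}
Use \eqref{Freeze} and \eqref{It3} on the intervals $[t_{J_{p+1}},t_{J_p}]$ with $q\le p<n-1$, and \eqref{It3} on $(0,t_{J_{n-1}})$. This yields
\[
  \sup_{n>q}\int_0^{t_{J_q}}\|v_n\|_{L^2}^2\,dt\lesssim\sum_{p\geq q}\bigl(\rho_p\|G_p\|+4^{-p}\bigr)\longrightarrow0\qquad\text{as }q\to\infty .
\]
Hence $v_n\to u$ in $L^2((0,T)\times\T)$. Since $G_n\to0$ in $L^1$, the limit is a weak solution with datum $\uin$. It is locally bounded for $t>0$, and therefore smooth there (Remark~\ref{Bounded}).

We have $|u-v|\le\delta$ for $t\geq t_{J_0}$, so $\sum_{j<J_0}\Rey_j(u-v)\lesssim\delta$. By \eqref{It3}, \eqref{Freeze} and the choice of $J_q$,
\[
  \sum_{J_q\le j<J_{q+1}}\Rey_j(u-v)\lesssim\rho_q+2^{-q}\delta\lesssim\frac\delta{q+1}.
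\]
Raising to the power $r>1$ and summing over $q$ gives \eqref{MainEst}.

Finally, the shear flows $c\,e^{-t\mu(2\pi)}\sin(2\pi x_1)e_2$, $c\in\R$, are smooth solutions. Taking them as $v$, with $\delta$ small, gives infinitely many distinct solutions $u$.
\end{proof}

\section{Preliminaries on Fourier multipliers}\label{s:mult}

\subsection{Kernel bounds}
Set $w_t(x)=(\ell(t)+|x|)^{-4}$. We have $\|w_t\|_{L^1}\lesssim\ell(t)^{-1}$ and $\|w_t\|_{L^2}^2\lesssim\ell(t)^{-5}$.

\begin{prop}\label{Kernel}
For $0<t\le T$,
\begin{gather}
  |K_t(x)|+t|\partial_tK_t(x)|\lesssim w_t(x),\qquad|\nabla K_t(x)|\lesssim(\ell(t)+|x|)^{-5},\label{KernelEst}\\
  \|e^{-tD}f\|_{L^\infty}+\ell(t)\|\nabla e^{-tD}f\|_{L^\infty}\lesssim\|f\|_{L^\infty}.\notag
\end{gather}
If $2\le\theta\le\frac52$ and $T$ is small enough, depending on $\mu$, the constants in \eqref{KernelEst} are absolute.
\end{prop}

\begin{proof}
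Let $n\in\{1,2\}$, and let $m$ be a function on $\R^3$ with
\begin{equation}\label{Symbol}
  |\partial^\nu m(\zeta)|\lesssim|\zeta|^{n-|\nu|}(1+|\zeta|)^{-10}\qquad\text{for }|\nu|\le6 .
\end{equation}
The dyadic piece of $m$ at $|\zeta|\approx2^j$ has inverse Fourier transform bounded by $C2^{j(3+n)}(1+2^j)^{-10}(1+2^j|y|)^{-6}$. Summing over $j\in\Z$ gives $|\check m(y)|\lesssim(1+|y|)^{-3-n}$.

Let $\mu_t(\zeta)=t\tilde\mu(|\zeta|/\ell(t))$. Then $\mu_t\le|\zeta|^2$ for $|\zeta|\le1$, $\mu_t\geq|\zeta|^2$ for $|\zeta|\geq1$, and $|\partial^\nu\mu_t|\lesssim|\zeta|^{-|\nu|}\mu_t$. Let $b$ be smooth away from the origin and homogeneous of degree one. Uniformly in $t$, the symbols $e^{-\mu_t}b$ and $\mu_te^{-\mu_t}b$ satisfy \eqref{Symbol} with $n=1$, while $\zeta_ie^{-\mu_t}b$ and $e^{-\mu_t}-e^{-|\zeta|^2}$ satisfy it with $n=2$.

After rescaling by $\ell(t)$ we obtain all the claims on $\R^3$, with $\tilde\mu$ in place of $\mu$. The kernels decay at least like $|x|^{-4}$, so Poisson summation transfers the bounds to $\T$. The constants so far are absolute if $2\le\theta\le\frac52$ and $\ell(T)\le1$.

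Replacing $\tilde\mu$ by $\mu$ changes finitely many Fourier modes. It changes $K_t$, $\nabla K_t$, $t\partial_tK_t$ and the kernel of $e^{-tD}$ by trigonometric polynomials of size $O(t)$, and these are at most $1$ when $T$ is small.
\end{proof}

\begin{oss}\label{Bounded}
The norms $\|K_t\|_{L^1}\lesssim\ell^{-1}$ and $\|\nabla K_t\|_{L^1}\lesssim\ell^{-2}$ are integrable in time. The usual Picard iteration therefore shows that \eqref{MainEq} is locally well posed in $L^\infty$. Bounded weak solutions are unique and depend continuously on the datum in $L^\infty$. They are smooth after the initial time, with bounds on all derivatives that depend only on the $L^\infty$ bound and on the elapsed time.
\end{oss}

For a non-negative function $f(t,x)$ let
\[
  \B f(t)=\int_0^tw_{t-s}*f(s)\,ds,\qquad\text{so that}\qquad|\K F|\lesssim\B|F| .
\]
For $\eps>0$ let
\[
  \phi_\eps(t,x)=(\eps+\ell(t)+|x|)^{-4},\qquad
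  \Sigma(\eps)=\int_0^T\frac{dt}{\ell(t)(\eps+\ell(t))^4}.
\]
The last integrand is decreasing. Hence
\begin{equation}\label{SigmaEst}
  \int_0^T\!\!\int_{\T}\phi_\eps^2\lesssim\Sigma(\eps),\qquad
  \sum_{j\geq0}\frac{t_j}{\ell(t_j)(\eps+\ell(t_j))^4}\lesssim\Sigma(\eps),
\end{equation}
and $t\,\ell(t)^{-1}(\eps+\ell(t))^{-4}\le\Sigma(\eps)$ for all $t\le T$.

\begin{lemma}\label{Weights}
On $(0,T]\times\T$,
\[
  \B(\ell^{-2})\lesssim\frac\omega\ell,\qquad
  \B(\phi_\eps^2)\lesssim\Sigma(\eps)\,\phi_\eps,\qquad
  \B\Bigl(\frac{\phi_\eps}\ell\Bigr)\lesssim\omega\,\phi_\eps .
\]
\end{lemma}

\begin{proof}
The first bound follows from $\int_0^t\ell(t-s)^{-1}\ell(s)^{-2}ds\lesssim t\,\ell(t)^{-3}$, which we obtain by splitting at $t/2$.

For the other two let $d=\eps+\ell(t)+|x|$. Since $\ell$ is subadditive, each $(s,y)$ satisfies
\[
  \ell(t-s)+|x-y|\geq\tfrac d2\qquad\text{or}\qquad\eps+\ell(s)+|y|\geq\tfrac d2 .
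\]
In the first region $w_{t-s}(x-y)\le16d^{-4}$. There we use $\iint\phi_\eps^2\lesssim\Sigma(\eps)$ and $\int_0^t\!\int\phi_\eps/\ell\lesssim\omega(t)$.

In the second region $\phi_\eps(s,y)\le16d^{-4}$. Its contribution to $\B(\phi_\eps^2)$ is at most $Cd^{-8}t/\ell(t)\lesssim\Sigma(\eps)d^{-4}$. Its contribution to $\B(\phi_\eps/\ell)$ is at most
\[
 Cd^{-4}\int_0^t\frac{ds}{\ell(t-s)\ell(s)}\lesssim\omega(t)d^{-4}. \qedhere
\]
\end{proof}

\subsection{The stress of a stresslet}
For a unit vector $\xi$ let $b_\xi(k)=P_k(\xi\otimes\xi)k=(\xi\cdot k)P_k\xi$. Both constructions rest on the positivity of the first coefficient in the next formula.

\begin{lemma}\label{Average}
The mean of $b_\xi\otimes b_\xi$ over the unit sphere is
\[
  Q_\xi=\frac1{21}\,\xi\otimes\xi+\frac1{35}\,I .
\]
\end{lemma}

\begin{proof}
By rotational symmetry the mean is a linear combination of $\xi\otimes\xi$ and $I$. On the sphere, $c=\xi\cdot k$ is uniformly distributed in $[-1,1]$. The mean of $|b_\xi|^2=c^2(1-c^2)$ is $\frac{14}{105}$, and the mean of $(b_\xi\cdot\xi)^2=c^2(1-c^2)^2$ is $\frac8{105}$. So the eigenvalues are $\frac8{105}$ along $\xi$ and $\frac3{105}$ on $\xi^\perp$.
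\end{proof}

Fix a radial function $\varphi\geq0$ in $C_c^\infty(\{|x|<\frac12\})$ with integral one. For $\eps\le1$, regard $\varphi_\eps=\eps^{-3}\varphi(\cdot/\eps)$ as a function on $\T$, and set
\[
  \sigma(\eps)=\sum_k|\hat\varphi(\eps k)|^2\frac{|k|^2}{2\mu(|k|)} .
\]

\begin{lemma}\label{LatticeSum}
Assume \eqref{Diverge}. As $\eps\to0$ we have $\sigma(\eps)\to\infty$, $\Sigma(\eps)\lesssim\sigma(\eps)$, and
\[
  \frac1{\sigma(\eps)}\sum_k|\hat\varphi(\eps k)|^2\frac{b_\xi(k)\otimes b_\xi(k)}{2\mu(|k|)}\longrightarrow Q_\xi .
\]
\end{lemma}

\begin{proof}
Let $N(\eps)=\int_1^{1/\eps}\lambda^4\mu^{-1}d\lambda$. Since $\hat\varphi\geq\frac12$ on the unit ball, $\sigma\gtrsim N\to\infty$. Define $t_\eps$ by $\ell(t_\eps)=\eps$. By \eqref{Potter} and \eqref{EllInt},
\[
 \Sigma(\eps)\lesssim t_\eps\eps^{-5}+\int_{t_\eps}^T\ell^{-5}dt\lesssim\int_{t_\eps}^T\ell^{-5}dt\lesssim N(\eps).
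\]

Now compare the two sums with the corresponding integrals. For large $|k|$, each summand varies by at most $C|k|\mu(|k|)^{-1}(1+\eps|k|)^{-10}$ on the cube of side $2\pi$ centred at $k$. The sum of $|k|^2\mu(|k|)^{-1}(1+\eps|k|)^{-10}$ is $O(N)$. Because of the extra factor $|k|^{-1}$ and because $N\to\infty$, the total error is $o(N)$. The weight in the integrals is radial, so Lemma~\ref{Average} applies.
\end{proof}

\subsection{Uniqueness}
Let $u,\tilde u$ be weak solutions with the same datum, and let $F=u\otimes u-\tilde u\otimes\tilde u$. Then $F\in L^1((0,T)\times\T)$ and $u-\tilde u=\K F$.

\begin{proof}[Proof of Theorem~\ref{MainThm}(1)]
Young's inequality in time, for each mode, and Plancherel's identity give
\[
  \|\K F\|_{L^2((0,\tau)\times\T)}^2\le\Bigl(\sum_k\frac{|k|^2}{2\mu(|k|)}\Bigr)\|F\|_{L^1((0,\tau)\times\T)}^2 .
\]
The sum is finite when \eqref{Diverge} fails. Therefore
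\[
 \|u-\tilde u\|_{L^2}\lesssim(\|u\|_{L^2}+\|\tilde u\|_{L^2})\|u-\tilde u\|_{L^2}\qquad\text{on }(0,\tau)\times\T .
\]
For small $\tau$ this forces $u=\tilde u$ on $(0,\tau)$, and finitely many such steps cover $(0,T)$.

For almost every $t_0$ we have $u(t_0)\in L^2$. Here $\theta\geq\frac52$, so $\mu(\lambda)\gtrsim\lambda^4$. The energy method of Lions \cite{L69} then gives a solution with datum $u(t_0)$ that is smooth for $t>t_0$. By uniqueness it coincides with $u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MainThm}(3)]
Let $a(t)=\|u(t)\|_{L^\infty}+\|\tilde u(t)\|_{L^\infty}$. Then
\[
  \|F(t)\|_{L^1}\le a(t)\|\K F(t)\|_{L^1}\lesssim a(t)\int_0^t\frac{\|F(s)\|_{L^1}}{\ell(t-s)}\,ds .
\]
On $[t_{j+1},t_j]$ we have $a\lesssim(\Rey_j(u)+\Rey_j(\tilde u))\,\ell(t_j)/t_j$. For any $s$, the integral of $\ell(t-s)^{-1}$ over the part $t>s$ of this interval is at most $Ct_j/\ell(t_j)$. Hence
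\[
  \int_0^{t_J}\|F\|_{L^1}dt\lesssim\sum_{j\geq J}\bigl(\Rey_j(u)+\Rey_j(\tilde u)\bigr)\int_0^{t_J}\|F\|_{L^1}dt .
\]
For large $J$ we obtain $F=0$, and so $u=\tilde u$, on $(0,t_J)$. At later times both solutions are bounded, and Remark~\ref{Bounded} applies.
\end{proof}

\section{Proof of the Iteration Lemma}\label{s:iter}

We replace $G$ by a fine array of concentrated stresses with slightly smaller total mass. The Reynolds stress of the resulting flow supplies the missing mass in a very short time. In this section we assume \eqref{Diverge}.

\subsection{Nonlinear stresslets}

\begin{prop}\label{Block}
Let $\rho>0$ be small enough, depending on $\mu$ and $T$. For all small $\alpha>0$ there is $\eps=\eps(\alpha)$, with $\eps\to0$ as $\alpha\to0$ and $\alpha\Sigma(\eps)\lesssim\rho$, such that the following holds. For each unit vector $\xi$ there is a weak solution $V_\xi$ on $(0,T)$ with datum $-\alpha\,\PP\Div(\varphi_\eps\,\xi\otimes\xi)$ such that $|V_\xi|\lesssim\alpha\phi_\eps$ and
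\begin{equation}\label{BlockStress}
  \limsup_{\alpha\to0}\Bigl|\frac1\alpha\int_0^T\!\!\int_{\T}V_\xi\otimes V_\xi\,dx\,dt-\rho\,Q_\xi\Bigr|\lesssim\rho^2 .
\end{equation}
\end{prop}

\begin{proof}
The function $\sigma$ is continuous on $(0,1]$ and tends to infinity at zero. So for small $\alpha$ we can choose $\eps$ with $\alpha\sigma(\eps)=\rho$. Then $\eps\to0$, and $\alpha\Sigma(\eps)\lesssim\rho$ by Lemma~\ref{LatticeSum}.

Let $V^0=\alpha K_t*(\varphi_\eps\,\xi\otimes\xi)$. We claim that $|V^0|\lesssim\alpha\phi_\eps$. If $\ell(t)+|x|\geq2\eps$, this follows from \eqref{KernelEst}. Otherwise it follows from $|V^0|\le\alpha\sum_k|k||\hat\varphi(\eps k)|\lesssim\alpha\eps^{-4}$.

By Lemma~\ref{Weights}, $\B(\alpha^2\phi_\eps^2)\lesssim\rho\,\alpha\phi_\eps$. For small $\rho$, the map $V\mapsto V^0+\K(V\otimes V)$ is therefore a contraction on a ball for the norm $\sup|V|/(\alpha\phi_\eps)$. Its fixed point $V_\xi$ satisfies
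\[
  |V_\xi|\lesssim\alpha\phi_\eps,\qquad|V_\xi-V^0|\lesssim\rho\,\alpha\phi_\eps .
\]
By \eqref{SigmaEst}, $\iint|V_\xi\otimes V_\xi-V^0\otimes V^0|\lesssim\rho\alpha^2\Sigma(\eps)\lesssim\rho^2\alpha$. Finally, by Plancherel's identity and Lemma~\ref{LatticeSum},
\[
  \frac1\alpha\int_0^T\!\!\int_{\T}V^0\otimes V^0
  =\alpha\sum_k|\hat\varphi(\eps k)|^2\bigl(1-e^{-2T\mu(|k|)}\bigr)\frac{b_\xi(k)\otimes b_\xi(k)}{2\mu(|k|)}\longrightarrow\rho\,Q_\xi .\qedhere
\]
\end{proof}

\subsection{The new stress}
Let $L=\|\Tr G\|_{L^\infty}>0$. Diagonalise $G$ measurably, and replace each eigenvector by a nearest point of a finite $\rho^2$-net $\Lambda$ of the unit sphere. This gives measurable functions $a_\xi\geq0$, $\xi\in\Lambda$, with
\begin{equation}\label{Decomp}
  \sum_\xi a_\xi=\Tr G,\qquad\Bigl|G-\sum_\xi a_\xi\,\xi\otimes\xi\Bigr|\lesssim\rho^2\Tr G .
\end{equation}

Let $h=n^{-2}$, where $n$ is a large integer, and apply Proposition~\ref{Block} with $\alpha=Lh^3$. From now on $h\to0$ along a subsequence for which the limits
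\[
  \Gamma_\xi=\lim\frac1\alpha\int_0^T\!\!\int_{\T}V_\xi\otimes V_\xi,\qquad\xi\in\Lambda,
\]
exist. By \eqref{BlockStress}, $|\Gamma_\xi-\rho Q_\xi|\lesssim\rho^2$. Set
\[
  \gamma=\Bigl(1+\frac\rho{21}\Bigr)^{-1},\qquad
  H_0=G-\gamma\sum_\xi a_\xi(\xi\otimes\xi+\Gamma_\xi)+\frac{\gamma\rho}{35}(\Tr G)I,
\]
and $H=H_0+|H_0|I$. By \eqref{Decomp} and the form of $Q_\xi$, the field $H$ is a stress with $\Tr H\lesssim\rho^2\Tr G$. It does not depend on $h$, and
\begin{equation}\label{Match}
  H+\gamma\sum_\xi a_\xi(\xi\otimes\xi+\Gamma_\xi)-G\quad\text{is a scalar multiple of }I .
\end{equation}

Next we choose disjoint subsets $X_\xi$ of the lattice $h\Z^3/\Z^3$. Divide $\T$ into $n^3$ half-open cubes of side $1/n$. Each cube $\mathcal Q$ contains $n^3$ lattice points, and we assign $\lfloor\gamma\alpha^{-1}\int_{\mathcal Q}a_\xi\rfloor$ of them to $X_\xi$. This is possible because $\sum_\xi a_\xi\le L$. The total rounding error has mass at most $\alpha n^3=Ln^{-3}$ for each $\xi$. Hence, in the sense of measures,
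\begin{equation}\label{Atoms}
  \alpha\sum_{y\in X_\xi}\delta_y\rightharpoonup\gamma a_\xi .
\end{equation}
Let $X=\bigcup_\xi X_\xi$, so that $\alpha\,\#X\le\gamma\|G\|$. The new stress is
\[
  G'=H+\alpha\sum_\xi\sum_{y\in X_\xi}\varphi_\eps(\cdot-y)\,\xi\otimes\xi .
\]
For small $h$ it is nonzero. Its mass is at most $(\gamma+C\rho^2)\|G\|$, which proves \eqref{It1} if $\rho_0$ is small.

\subsection{The perturbation}
For $y\in X_\xi$ write $V_y(t,x)=V_\xi(t,x-y)$ and $\phi_y(t,x)=\phi_\eps(t,x-y)$. Set
\[
  U=\sum_{y\in X}V_y,\qquad Y=U\otimes U-\sum_{y\in X}V_y\otimes V_y,\qquad\Phi=\alpha\sum_{y\in X}\phi_y .
\]
Given $x$, all the terms of $\Phi$ other than the one of a nearest lattice point add up to at most
\[
  Lh^3\sum_{m\in\Z^3\setminus\{0\}}\bigl(\ell(t)+\tfrac h2|m|\bigr)^{-4}\lesssim\frac L{\ell(t)} .
\]
It follows that
\begin{equation}\label{PhiPoint}
 \begin{gathered}
  |U|\lesssim\Phi,\qquad|Y|\lesssim\frac{L\Phi}\ell,\\
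  \Phi\lesssim\frac\alpha{(\eps+\ell)^4}+\frac L\ell,\qquad
  \Phi^2\lesssim\alpha^2\sum_{y\in X}\phi_y^2+\frac{L^2}{\ell^2}.
 \end{gathered}
\end{equation}
Recall that $\alpha\Sigma(\eps)\lesssim\rho$. Lemma~\ref{Weights} and \eqref{SigmaEst} now give
\begin{gather}
  \B(\Phi^2)\lesssim\rho\,\Phi+L^2\frac\omega\ell,\qquad\B\Bigl(\frac\Phi\ell\Bigr)\lesssim\omega\,\Phi,\label{PhiB}\\
  \int_0^\tau\!\!\int_{\T}\Phi^2\lesssim\rho\|G\|+L^2\omega(\tau)\qquad\text{for }\tau\le T.\label{PhiL2}
\end{gather}

The field $u_h=U+z$ is a solution with datum $\uin-\PP\Div G'$ if and only if
\begin{equation}\label{zEq}
  z=e^{-tD}\uin+K_t*H+\K\bigl(Y+U\otimes z+z\otimes U+z\otimes z\bigr).
\end{equation}
Choose $A\geq1$, independent of $h$, such that $|e^{-tD}\uin|+|K_t*H|\le A/\ell$. We solve \eqref{zEq} with the weight
\[
  \Psi=\sqrt\omega\,\Phi+\frac1\ell .
\]
Since $\omega$ is increasing, \eqref{PhiPoint}, \eqref{PhiB} and Lemma~\ref{Weights} imply, as long as $\omega\le1$,
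\begin{gather*}
  \B|Y|\lesssim L\sqrt\omega\,\Psi,\qquad
  \B(\Phi\Psi)\lesssim\bigl(\rho+(1+L^2)\sqrt\omega\bigr)\Psi,\\
  \B(\Psi^2)\lesssim(1+L^2)\sqrt\omega\,\Psi .
\end{gather*}
Take $\rho_0$ small, depending only on $\mu$ and $T$. Then take $\tau_0\le T$ small, depending on $A$ and $L$ but not on $h$, with $2A\sqrt{\omega(\tau_0)}\le1$. On $(0,\tau_0]$ the right-hand side of \eqref{zEq} is a contraction of the ball $|z|\le2A\Psi$, for the norm $\sup|z|/\Psi$. We obtain a weak solution $u_h$ on $(0,\tau_0)$ with
\begin{equation}\label{uhBound}
  |u_h|\lesssim\Phi+\frac A\ell .
\end{equation}

\subsection{Identifying the limit}
By \eqref{PhiPoint} and \eqref{uhBound}, the fields $u_h$ are uniformly bounded for $t$ away from zero. By Remark~\ref{Bounded}, along a further subsequence they converge locally uniformly on $(0,\tau_0]\times\T$ to a field $\bar u$. Since $\alpha\to0$, we have $|\bar u|\lesssim(L+A)/\ell$. By \eqref{PhiL2} the fields $u_h$ are bounded in $L^2$, so they also converge weakly in $L^2$.

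To pass to the limit in the quadratic term, write
\[
  u_h\otimes u_h=\sum_{y\in X}V_y\otimes V_y+N_h,\qquad N_h=Y+U\otimes z+z\otimes U+z\otimes z .
\]
We have $\sum_y|V_y|^2\lesssim\alpha\ell^{-4}\Phi$, which tends to zero locally uniformly for $t>0$. Hence $N_h\to\bar u\otimes\bar u$ locally uniformly there.

In the next two estimates $C$ is independent of $h$ and $\tau$. By \eqref{PhiL2} and \eqref{EllInt}, the norm of $\Psi$ in $L^2((0,\tau)\times\T)$ is at most $C\sqrt{\omega(\tau)}$. Since $|N_h|\le C(\Phi\Psi+\Psi^2)$, we get
\[
  \int_0^\tau\!\!\int_{\T}|N_h|\le C\sqrt{\omega(\tau)}\qquad\text{for }\tau\le\tau_0 .
\]
Therefore $N_h\to\bar u\otimes\bar u$ in $L^1((0,\tau_0)\times\T)$.

The fields $\alpha^{-1}V_\xi\otimes V_\xi$ are bounded in $L^1$. Outside any neighbourhood of $(0,0)$ they are $O(\alpha)$, because $|V_\xi|\lesssim\alpha\phi_\eps$. So they converge to $\Gamma_\xi\delta_{(0,0)}$. Let $\psi$ be a test function as in \eqref{Weak}, supported in $t<\tau_0$. By \eqref{Atoms} and the uniform continuity of $\nabla\psi$,
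\[
  \int_0^{\tau_0}\!\!\int_{\T}\sum_{y\in X}V_y\otimes V_y:\nabla\psi\longrightarrow\gamma\sum_\xi\int_{\T}a_\xi\,\Gamma_\xi:\nabla\psi(0)\,dx .
\]
The datum of $u_h$ contributes $\int\uin\cdot\psi(0)+\int G':\nabla\psi(0)$ to \eqref{Weak}, and
\[
  \int_{\T}G':\nabla\psi(0)\,dx\longrightarrow\int_{\T}\Bigl(H+\gamma\sum_\xi a_\xi\,\xi\otimes\xi\Bigr):\nabla\psi(0)\,dx .
\]
By \eqref{Match} and $\Div\psi=0$, the two limits add up to $\int G:\nabla\psi(0)$. Thus $\bar u$ is a weak solution on $(0,\tau_0)$ with datum $\uin-\PP\Div G$. Theorem~\ref{MainThm}(3) gives $\bar u=u_G$ on $(0,\tau_0]$.

\subsection{Conclusion of the proof}
We have shown that $u_h(\tau_0)\to u_G(\tau_0)$ in $L^\infty$. By Remark~\ref{Bounded}, for small $h$ the solution $u_h$ extends to $(0,T]$, and $u_h\to u_G$ locally uniformly on $(0,T]\times\T$. For fixed $h$ the function $\Phi$ is bounded, so \eqref{uhBound} shows that $G'$ is admissible and $u_{G'}=u_h$.

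Let $t_J\le\tau_0$. By \eqref{uhBound}, \eqref{PhiL2}, \eqref{PhiPoint}, \eqref{SigmaEst} and \eqref{EllInt},
\begin{gather*}
  \int_0^{t_J}\|u_h\|_{L^2}^2dt\lesssim\rho\|G\|+(L^2+A^2)\,\omega(t_J),\\
  \sum_{j\geq J}\Rey_j(u_h)\lesssim\rho+(L+A)\,\omega(t_J).
\end{gather*}
These bounds are uniform in $h$, so \eqref{It3} holds for all sufficiently large $J$. Given such a $J$ and $\eta>0$, we take $h$ so small that \eqref{It2} holds. This proves Lemma~\ref{IterLemma}.\qed

\section{Solutions with a point singularity}\label{s:point}

In this section we prove Theorem~\ref{PointThm}. Near the threshold a single stresslet sustains itself, and one fixed point argument replaces the iteration.

Condition \eqref{Diverge} implies $\theta\le\frac52$, and we may assume $\theta\geq2$. We take $T$ so small that $\ell(T)\le1$ and the constants in \eqref{KernelEst} are absolute. The constants in \eqref{EllInt} are absolute too, since $\vartheta\geq3$. All implicit constants below are absolute.

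\subsection{The equation for the strength}
Call a field $v$ \emph{symmetric} if $v(t,Ox)=Ov(t,x)$ whenever $O$ changes the sign of one coordinate or exchanges $x_1$ and $x_2$. For such a field,
\begin{equation}\label{Diag}
  \int_{\T}v\otimes v\,dx=q_v\,e_3\otimes e_3+p_vI,\qquad q_v(t)=\int_{\T}(v_3^2-v_1^2)\,dx,
\end{equation}
for a scalar function $p_v(t)$.

Let $Z(t,x)=K_t(x)(e_3\otimes e_3)$, the field with Fourier coefficients $-ie^{-t\mu(|k|)}b_{e_3}(k)$. It is symmetric and $|Z|\lesssim w_t$. By \eqref{Slow}, $\mu_t(\zeta)\to|\zeta|^{2\theta}$ as $t\to0$. Plancherel's identity writes $\ell^5q_Z$ as a Riemann sum, and Lemma~\ref{Average} gives
\[
  \lim_{t\to0}\ell(t)^5q_Z(t)=\frac1{21(2\pi)^3}\int_{\R^3}|\zeta|^2e^{-2|\zeta|^{2\theta}}d\zeta .
\]
After decreasing $T$, we have $q_Z\approx\ell^{-5}$ on $(0,T]$.

Let $\|v\|_*=\sup|v(t,x)|/w_t(x)$, and let $\mathcal V$ be the set of symmetric fields with $\|v-Z\|_*\le c_1$. We fix the absolute constant $c_1>0$ so small that $q_v\approx\ell^{-5}$ for all $v\in\mathcal V$. For $v\in\mathcal V$ define
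\[
  S_v(t)=\Bigl(\kappa+\int_t^Tq_v(s)\,ds\Bigr)^{-1}.
\]
Then $S_v\approx S_0$. Since $|q_v-q_{\tilde v}|\lesssim\|v-\tilde v\|_*\ell^{-5}$ on $\mathcal V$, we also have
\begin{equation}\label{SLip}
  |S_v/S_{\tilde v}-1|\lesssim\|v-\tilde v\|_* .
\end{equation}

Let $u=S_vv$. Then $S_v'=S_v^2q_v=q_u$, and \eqref{Diverge} gives $S_v(0^+)=0$. Hence
\begin{equation}\label{SInt}
  S_v(t)=\int_0^tq_u(s)\,ds .
\end{equation}
Moreover $u$ is square integrable, because $\|u(t)\|_{L^2}^2\lesssim S_0^2\ell^{-5}=S_0'$.

For $F\in L^1$ define
\[
  \mathcal NF(t,x)=\int_0^t\!\!\int_{\T}\bigl(K_{t-s}(x-y)-K_t(x)\bigr)F(s,y)\,dy\,ds .
\]
By \eqref{Diag} and \eqref{SInt}, $\K(u\otimes u)=S_vZ+\mathcal N(u\otimes u)$. Thus $u$ is a weak solution with zero datum as soon as
\begin{equation}\label{vEq}
  v=Z+\frac1{S_v}\,\mathcal N\bigl(S_v^2\,v\otimes v\bigr).
\end{equation}

\subsection{Estimating the remainder}
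Set
\[
  R_*=\sup_{0<t\le T}\frac{t\,S_0(t)}{\ell(t)^5}.
\]

\begin{lemma}\label{Remainder}
If $|F(s,y)|\le S_0(s)^2w_s(y)^2$, then $|\mathcal NF(t,x)|\lesssim R_*S_0(t)w_t(x)$.
\end{lemma}

\begin{proof}
Let $d=\ell(t)+|x|$ and $E=\{(s,y):s\le t/2,\ |y|\le d/4\}$. On $E$ we have $\ell(t-s)\geq\ell(t)/2$. By \eqref{KernelEst} and the mean value theorem,
\[
  |K_{t-s}(x-y)-K_t(x)|\lesssim d^{-4}\Bigl(\frac st+\frac{|y|}{\ell(t)}\Bigr).
\]
We have $\int|y|w_s^2\,dy\lesssim\ell(s)^{-4}$, and $S_0(s)^2\ell(s)^{-5}\le R_*S_0(t)/s$ because $S_0$ is increasing. By \eqref{Potter}, the contribution of $E$ is at most
\[
  Cd^{-4}R_*S_0(t)\int_0^t\Bigl(\frac st+\frac{\ell(s)}{\ell(t)}\Bigr)\frac{ds}s\lesssim d^{-4}R_*S_0(t).
\]

Outside $E$, either $s>t/2$ or $|y|>\ell(t)/4$. Therefore
\[
  \iint_{E^c}|F|\lesssim S_0(t)^2\,t\,\ell(t)^{-5}\le R_*S_0(t).
\]
This controls the term with $K_t(x)$. It also controls the term with $K_{t-s}(x-y)$ on the set where $\ell(t-s)+|x-y|\geq d/2$. On the remaining set $\ell(s)+|y|\geq d/2$, so $|F|\lesssim S_0(t)^2d^{-8}$. That set contributes at most
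\[
  CS_0(t)^2d^{-8}\frac t{\ell(t)}\lesssim R_*S_0(t)\,d^{-4}.\qedhere
\]
\end{proof}

\subsection{Conclusion of the proof}
The right-hand side of \eqref{vEq} is symmetric when $v$ is. By Lemma~\ref{Remainder} and \eqref{SLip}, it lies within distance $CR_*$ of $Z$, and it is Lipschitz on $\mathcal V$ with constant $CR_*$. So it is a contraction of $\mathcal V$ whenever $R_*\le c_2$, for an absolute constant $c_2>0$.

By \eqref{Slow}, $\ell(\lambda t)/\ell(t)\to\lambda^{1/(2\theta)}$ as $t\to0$. Fatou's lemma gives
\[
  \liminf_{t\to0}\frac{\ell(t)^5}t\int_t^T\frac{ds}{\ell(s)^5}\geq\int_1^\infty\lambda^{-\frac5{2\theta}}d\lambda=\frac{2\theta}{5-2\theta},
\]
where the right-hand side is infinite for $\theta=\frac52$. Choose $\theta_0\in(2,\frac52)$ with $\frac{5-2\theta_0}{2\theta_0}<c_2$. For $\theta>\theta_0$ there is then $t'>0$ such that $tS_0\ell^{-5}\le c_2$ on $(0,t']$, for every $\kappa>0$. On $[t',T]$ the same bound holds when $\kappa$ is large, since $S_0\le1/\kappa$. Hence $R_*\le c_2$, and \eqref{vEq} has a solution $v\in\mathcal V$.

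The field $u=S_vv$ satisfies $u=\K(u\otimes u)$, so it is a weak solution with zero datum. It obeys $|u|\lesssim S_0w_t$, and it is smooth for $t>0$ by Remark~\ref{Bounded}. The inequalities $q_v\le\|v\|_{L^2}^2\lesssim\ell^{-5}$ give $\|u(t)\|_{L^2}\approx S_0\ell^{-5/2}$. Finally, \eqref{SInt} shows that $\int_0^Tq_u\,dt=1/\kappa$, so different values of $\kappa$ give different solutions. This proves Theorem~\ref{PointThm}.\qed

\end{document}
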